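# Percolation clusters on random triangulations and stable gaskets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Curien and Kortchemski found the scaling limit of the boundary of a large site percolation cluster on the Uniform Infinite Planar Triangulation. We find the scaling limit of the entire cluster, for its chemical distance, in all three regimes. Given a long boundary, the cluster converges to a Brownian disk, a stable gasket of index 7/6 with a boundary, or the Brownian tree. At criticality we also condition on the volume, and prove the convergence to the stable gasket predicted by Bernardi, Curien and Miermont. These results follow from invariance principles for non-bipartite Boltzmann maps, which cover the stable carpets and gaskets of every index $\alpha\in(1,2)$.

## 1. Introduction

In [CK15], Curien and Kortchemski described the boundary of a large percolation cluster on the Uniform Infinite Planar Triangulation (UIPT). This paper describes the cluster itself. Clusters are Boltzmann maps having faces of odd degree, and our main work is to obtain the scaling limits of such maps.

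Maps are planar and rooted, and may have loops and multiple edges. We write $v(M)$ for the number of vertices of $M$. We equip the vertices with the graph distance and the uniform probability measure, and $\lambda\cdot M$ denotes this space with distances multiplied by $\lambda$. Unless otherwise stated, spaces converge in distribution for the Gromov–Hausdorff–Prokhorov topology.

**Percolation on the UIPT.** Color each vertex of the UIPT [AS03] white with probability $a$ and black otherwise, independently. The threshold is $1/2$, and critical clusters are finite [Ang03]. The white cluster of the origin is a map, whose graph distance is called the *chemical distance*.

Suppose that the root edge goes from a white vertex to a black one. The face of the cluster containing this black vertex is the *outer face*, and its degree is the *perimeter*. The *hull* is the cluster together with the contents of its other faces. Let $\mathcal C_a(n)$ be the cluster conditioned on having perimeter $n$ and a finite hull.

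Theorem 1.2 of [CK15] concerns the boundary of $\mathcal C_a(n)$, with distances measured along the boundary. After rescaling, it converges to a circle if $a>1/2$, to the stable looptree $\mathscr L_{3/2}$ if $a=1/2$, and to the Brownian tree if $a<1/2$.

**The limiting spaces.** Let $X$ be a càdlàg function and $Z$ a continuous function on $[0,1]$. For $s\le t$, write $s\sim t$ if $X_{s-}=X_t=\inf_{[s,t]}X$, and set
$$\mathfrak z(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,1]}Z\Big).$$
Let $D^*$ be the largest pseudo-distance bounded by $\mathfrak z$ and vanishing on $\sim$. We denote by $\mathcal S(X,Z)$ the quotient space, with the image of Lebesgue measure. Below, $\beta$ and the $\beta_s$ are independent standard Brownian bridges.

1. Let $\alpha\in(1,2)$, and let $X$ be the normalized excursion of the spectrally positive stable process with Laplace exponent $\lambda^\alpha$. Denote its jumps by $\Delta_s$. Put $x_s^t=(\inf_{[s,t]}X-X_{s-})^+$ for $s\le t$, and let $Z$ be the continuous version of
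$$Z_t=\sum_{s\le t}\sqrt{\Delta_s}\,\beta_s(x_s^t/\Delta_s).$$
Then $\mathcal S_\alpha=\mathcal S(X,Z)$ is the *stable gasket* ($\alpha<3/2$) or *carpet* ($\alpha\ge3/2$) of [CMR25]. Its faces correspond to the jumps. Next, sample $(X,Z)$ and a jump time $s_*$ from the law proportional to $\mathbb E[\sum_s\Delta_s^{1+2\alpha}F(X,Z,s)]$. We call $\mathcal D_\alpha=\Delta_{s_*}^{-1/2}\cdot\mathcal S(X,Z)$ the *stable disk*. Its inner faces have lengths $\Delta_s/\Delta_{s_*}$, $s\ne s_*$.

2. Let $X$ be a Brownian motion run from $1$ until it hits $0$, at time $\sigma$, reparametrized linearly by $[0,1]$. Let $\underline X$ be its running infimum. Put $Z=\sqrt3\,\beta(\underline X)+Z^0$, where, given $X$, the process $Z^0$ is centered Gaussian with covariance $\inf_{[s,t]}(X-\underline X)$ and independent of $\beta$. Biasing by $1/\sigma$ turns $\mathcal S(X,Z)$ into the *free Brownian disk* $\mathrm{BD}$ of unit perimeter [BM17].

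3. If $X_t=1-t$ and $Z=\beta$, then $\mathcal S(X,Z)$ is the tree $\mathcal T_{\mathbf e}$ coded by a normalized Brownian excursion.

**Theorem 1.1 (The cluster given its perimeter).** *There are constants $\rho_a\in(0,1)$, with $\rho_{1/2}=3/4$, such that*
$$(\rho_a n)^{-1/2}\cdot\mathcal C_a(n)\ \xrightarrow[n\to\infty]{(d)}\ \begin{cases}3^{-1/2}\cdot\mathrm{BD}&\text{if }1/2<a<1,\\ \mathcal D_{7/6}&\text{if }a=1/2,\\ \mathcal T_{\mathbf e}&\text{if }0<a<1/2.\end{cases}$$

At criticality we can drop the finiteness of the hull, and we can condition on the volume instead. Recall that the critical Boltzmann triangulation has law proportional to $r_c^{v(T)}$, where $r_c=1/\sqrt{432}$.

**Theorem 1.2 (The critical cluster).** *Let $a=1/2$ and $\mathfrak s=\dfrac{3^{5/2}\,\Gamma(-7/6)}{2^{23/6}\sqrt\pi\,|\Gamma(-2/3)|}$.*

(i) *Condition the cluster only on having perimeter $n$. Multiplied by $(3n/4)^{-1/2}$, it converges to $\mathcal D_{7/6}$ biased by one plus the sum of the squared lengths of its inner faces.*

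(ii) *In the critical Boltzmann triangulation, condition the root edge on having two white ends and its cluster on having $n$ vertices. Multiplied by $(\mathfrak s n)^{-3/7}$, the cluster converges to $\mathcal S_{7/6}$.*

(iii) *In the UIPT, with the same conditioning and scaling, the limit is $\mathcal S_{7/6}$ biased by $\sum_s\Delta_s^2$. Moreover, given that the root edge has two white ends, the probability that its cluster has $n$ vertices is equivalent to a positive constant times $n^{-8/7}$.*

**Boltzmann maps.** Given nonnegative weights $\mathbf q=(q_d)_{d\ge1}$, set $w(M)=\prod_fq_{\deg f}$, the product being over faces. We always assume that $q_d>0$ for some odd $d$ and for some $d\geq3$, and that $\mathbf q$ is *admissible*: $\sum_Mw(M)v(M)<\infty$. It is *critical* if $\sum_Mw(M)v(M)^2=\infty$, and *subcritical* otherwise.

Let $\pi_d$ be the total weight of pointed maps whose root face has degree $d$, and let $\bar\pi(x)=\sum_{d>x}\pi_d$. A critical sequence is *regular* if $\bar\pi$ decays exponentially. It is *$\alpha$-stable* if $\bar\pi$ is regularly varying with index $-\alpha$, where $\alpha\in(1,2)$. A constant $\rho\in(0,1)$ attached to $\mathbf q$ is defined in (2.3).

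Let $M^{(n)}$ be a map with root face of degree $n$, chosen proportionally to the product of the weights of its other faces. Let $M_n$ be a map with $n$ vertices chosen proportionally to $w$, for those $n$ where this is possible.

**Theorem 1.3 (Given the perimeter).** *The space $(\rho n)^{-1/2}\cdot M^{(n)}$ converges to $3^{-1/2}\cdot\mathrm{BD}$ if $\mathbf q$ is regular critical, to $\mathcal D_\alpha$ if $\mathbf q$ is $\alpha$-stable, and to $\mathcal T_{\mathbf e}$ if $\mathbf q$ is subcritical.*

*If $\mathbf q$ is $\alpha$-stable with $\alpha<3/2$, consider also the boundary of $M^{(n)}$ with its own graph distance. Divided by a regularly varying sequence of index $\alpha-1/2$, it converges in the Gromov–Hausdorff sense to the stable looptree of index $1/(\alpha-1/2)$.*

For $\alpha=7/6$, the second statement gives back the looptree limit of [CK15].

**Theorem 1.4 (Given the volume).** *Let $\mathbf q$ be $\alpha$-stable, and choose $b_n$ so that $n\rho^{1+\alpha}|\Gamma(1-\alpha)|\,\bar\pi(b_n)\to1$. Then $b_n^{-1/2}\cdot M_n$ converges to $\mathcal S_\alpha$.*

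**Earlier work.** Bernardi, Curien and Miermont [BCM19] showed that percolation clusters are Boltzmann maps, and predicted Theorem 1.2(ii). Ménard [Mén22] computed the law of the cluster in the UIPT and its volume tail exponent $1/7$, which Theorem 1.2(iii) makes local.

For *bipartite* maps with large faces, Le Gall and Miermont [LGM11] obtained subsequential limits (see also [Mar18]), and Curien, Miermont and Riera [CMR25] proved convergence to $\mathcal S_\alpha$. The latter ask whether one can allow regularly varying tails or odd face degrees, and point to the re-rooting argument of Le Gall [LG13] as a route. Theorem 1.4 allows both, and rests on their theorem.

Also in the bipartite case, the Brownian disk limit is due to Bettinelli and Miermont [BM17], tree limits appear in [Mar22], and the looptree limit is due to Richier [Ric18]. Non-bipartite spheres with small faces were treated in [Mie06, AA21] using multitype trees, which [AA21] symmetrizes in order to center the labels.

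**Strategy and organization of the paper.** We erase the edges whose ends are equidistant from a marked vertex. What remains is a bipartite map coded by a one-type tree. Its labels are no longer uniform, but they are centered and sub-Gaussian. Section 2 describes this decomposition, and Section 3 studies the labels. Section 4 proves Theorems 1.3 and 1.4, and Section 5 applies them to percolation. Section 6 contains comments, and two computations are left to the appendix.

## 2. Decomposition of Boltzmann maps

### 2.1. Cells

Consider a map with at least two vertices, pointed at $v_*$. Label vertices by their distance to $v_*$, and call an edge *flat* if its ends have equal labels. Erasing the flat edges changes no label and leaves a connected bipartite map. The original map is recovered by drawing non-crossing chords in the faces, between corners with equal labels, and every such choice of chords is allowed.

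Accordingly, a *cell of size $k\geq1$* is a $2k$-gon with non-crossing chords (loops and multiple chords allowed) and a sign $\pm1$ on each side, such that the signs sum to zero in every inner face. One negative side is the root. Partial sums of the signs define *heights*. The weight of a cell is the product of $q_{\deg f}$ over its inner faces. Its *shape* is obtained by forgetting the root and the signs. We add a trivial cell of size $0$ and weight $1$.

Call an oriented edge *descending* if the label decreases along it. Apply the bijection of [BDG04] to the bipartite map, followed by that of [JS15]; this composition is described in [Mar18]. We get a weight-preserving bijection between pointed maps with a descending root edge and *decorated trees* with at least two vertices. These are plane trees in which each vertex $u$, with $k_u$ children, carries a cell of size $k_u$. The bijection has the following properties.

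List the vertices of the tree as $u_0,\dots,u_{N-1}$ in lexicographical order. Then $N-1$ is the number of non-flat edges. The leaves correspond to the vertices of the map other than $v_*$, and any other $u_i$ represents the same vertex as its last child.

For $0\le r<k_u$, let $\ell_u(r)$ be the height of the $r$-th negative side of the cell of $u$, counted from the root side and relative to it. Thus $\ell_u(0)=0$. Give the label $0$ to $u_0$, and give the child of $u$ that has $r$ siblings on its right the label of $u$ plus $\ell_u(r)$. If $L_i$ is the label of $u_i$, then for $i\le j$,
$$\begin{aligned}d(u_i,v_*)&=L_i-\min L+1,\\ d(u_i,u_j)&\le L_i+L_j-2\max\Big(\min_{[i,j]}L,\min_{[0,i]\cup[j,N-1]}L\Big)+2.\end{aligned}\tag{2.1}$$
The inequality is the usual one for the bipartite map, and flat edges can only shorten distances.

### 2.2. A Galton–Watson tree

Let $A_k$ be the total weight of the cells of size $k$. Let $R<\infty$ be the total weight of all decorated trees, including the one-vertex tree. Then $R=\sum_{k\ge0}A_kR^k$, so $\mu(k)=A_kR^{k-1}$ is a probability measure.

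Under the normalized weights, the tree is a $\mu$-Galton–Watson tree, and its cells are independent given the tree. Since it is finite, $\mu$ has mean at most $1$. We call the cell at its root a *$\mu$-cell*. The law $\mu$ is aperiodic: $q_1>0$ gives $\mu(1)>0$, and $q_{2j+1}>0$ with $j\ge1$ gives $\mu(2j)\mu(4j-1)>0$.

A *planted cell* is what can lie on one side of a chord; it may have no signed side. Its size is its number of negative sides. Let $S$ be the total weight of planted cells, with an extra factor $R$ per negative side. Decomposing at the first face gives
$$R-1=\sum_dq_d[z^{-1}](z+S+R/z)^{d-1},\qquad S=\sum_dq_d[z^0](z+S+R/z)^{d-1}.\tag{2.2}$$
These are the equations of [BDG04], and our assumptions imply $0<S<\infty$. Set
$$c=S+2\sqrt R,\qquad \rho=2\sqrt R/c.\tag{2.3}$$
Let $Y$ be the walk with steps $-1,0,1$ of probabilities $\rho/2,1-\rho,\rho/2$. Then
$$[z^h](z+S+R/z)^d=R^{-h/2}c^d\,\mathbb P(Y_d=h).$$

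The faces of a $\mu$-cell therefore form a Galton–Watson tree with a special root. Consider a face of degree $d$, and give chords the sign $0$. Apart from the root side or parent chord, its signs are the steps of $Y$, conditioned on $Y_{d-1}=1$ for the root face and on $Y_{d-1}=0$ otherwise. Each of these chords carries an independent planted cell.

The same decomposition applies at the root face of a pointed map of perimeter $n$. The signs of this face are the steps of $Y$ given $Y_n=0$, and its chords carry independent planted cells. Each of the $K$ negative sides of the resulting *boundary cell* carries an independent decorated $\mu$-Galton–Watson tree. In particular, the partition function of pointed maps of perimeter $d$ is $F_d^\bullet=c^d\,\mathbb P(Y_d=0)$, and $\pi_d=q_dF_d^\bullet$.

For $h\in\{0,1\}$, put $m_h=\sum_{d\ge2}(d-1)q_dc^{d-2}\,\mathbb P(Y_{d-2}=h)$.

**Lemma 2.1.** *We have $m_0<1$, and the size of a planted cell has finite mean $\chi$. The mean of $\mu$ is $m_0+m_1^2/(1-m_0)$, and it equals $1$ if and only if $\mathbf q$ is critical. In that case $\chi=\sqrt R/S$, and the mean number of faces of degree $d$ in a $\mu$-cell is*
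$$\nu_d=q_dc^{d-1}R^{-1/2}\,\mathbb P(Y_{d-1}\in\{0,1\}).$$

*Proof.* Differentiate (2.2) in $R$ and $S$. A non-root face has on average $m_0$ children and $\sqrt R\,m_1/S>0$ negative sides. The root face of a $\mu$-cell has on average $m_0$ negative sides and $Sm_1/\sqrt R>0$ chords.

Planted cells are finite, so $m_0\le1$. Equality would give $\mu$ an infinite mean. Hence $\chi=\sqrt R\,m_1/(S(1-m_0))$, and the formula for the mean follows. A $\mu$-cell has on average $Sm_1/(\sqrt R(1-m_0))$ non-root faces. If $\mu$ has mean $1$, then $m_1=1-m_0$, which gives $\chi$ and $\nu_d$.

If the mean is $1$, the expected number of leaves is infinite, so $\mathbf q$ is critical. If it is smaller, the total number $\mathsf e$ of edges has finite expectation. A pointed map with $\mathsf e'\ge1$ non-flat edges has $2\mathsf e/\mathsf e'$ times as many rootings as descending ones, and at most $2\mathsf e'$ vertices. Hence $\sum w(M)v(M)^2<\infty$. ∎

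### 2.3. Large cells

Put $\kappa=\rho/2+(1-\rho)\chi$. By Lemma 2.1, $\kappa=\rho$ when $\mathbf q$ is critical. A shape of size $k$ is *$\varepsilon$-good* if it has a face $f$, of degree $d$, such that:

- $|k-\kappa d|\le\varepsilon d$;
- all other faces have degree at most $\varepsilon d$;
- every arc of $j$ consecutive sides contains $\rho j/(2\kappa)$ sides of $f$, up to an error $\varepsilon d$.

**Lemma 2.2.** *Fix $\varepsilon>0$. The boundary cell for perimeter $d$ is $\varepsilon$-good, with $f$ the root face, with probability tending to $1$ as $d\to\infty$. The same holds for a $\mu$-cell with a distinguished face $f$ of degree $d$, its law being biased by the number of such faces.*

*Proof.* In both cases the sides of $f$, except at most one, form a conditioned walk $Y$ whose chords carry independent planted cells. The exceptional side is the root, or a chord behind which lies the rest of the cell. By the branching property, the law of this rest does not depend on $d$.

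The conditioning has polynomial probability. So, uniformly over arcs of $f$ and up to $o(d)$, signed sides and chords occur in proportions $\rho$ and $1-\rho$. The size and the total face degree of a planted cell have finite means. The law of large numbers gives the first and third conditions. The second holds because the maximum of $d$ independent copies of an integrable variable is $o(d)$. ∎

The next lemma is proved in the appendix.

**Lemma 2.3.** *Let $\mathbf q$ be $\alpha$-stable. Then $R\,\mu((x,\infty))\sim\rho^{1+\alpha}\bar\pi(x)$ as $x\to\infty$. Moreover, for each $\varepsilon>0$, the probability that a $\mu$-cell is not $\varepsilon$-good, and has its size or a face degree larger than $x$, is $o(\bar\pi(x))$.*

## 3. Study of the labels

### 3.1. Labels in one cell

**Lemma 3.1.** *Choose a cell uniformly among those with a given shape of size $k$, and put $\ell(k)=0$.*

(i) *We have $\mathbb E[\ell(r)]=0$ and $\|\ell(r)-\ell(r')\|_{16}\le C|r-r'|^{1/2}$, with $C$ universal.*

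(ii) *Along $\varepsilon$-good shapes with $\varepsilon\to0$ and $d\to\infty$, the process $((\rho d)^{-1/2}\ell(\lfloor kt\rfloor))_{0\le t\le1}$ converges to a standard Brownian bridge.*

*Proof.* Moving the root to the next negative side permutes the cells with the given shape. So the increments of $\ell$ are cyclically exchangeable. They sum to zero, hence they are centered.

Now fix the root side. The signs of the different faces are independent uniform balanced arrangements, conditioned on the event, of probability $1/2$, that the root is negative. Apply Hoeffding's inequality for sampling without replacement in each face. The sum $s$ of any $j$ consecutive signs satisfies
$$\mathbb P(|s|\ge x)\le4e^{-x^2/2j}.\tag{3.1}$$

Let $s_i$ be the sum of the first $i$ signs, starting with the root. If the $j$-th next negative side is preceded by $T$ sides, its relative height is $s_T=T-2j$. For an integer $x>0$, the event $s_T\ge x$ implies $s_{2j+x}\ge x$, and the event $s_T\le-x$ implies $s_{2j-x}\le-x$. So $\mathbb P(|s_T|\ge x)\le8e^{-x^2/(4j+2x)}$, which proves (i).

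For (ii), (3.1) and Kolmogorov's criterion show that $(s_{\lfloor2kt\rfloor}/\sqrt d)_t$ is tight, with continuous limits. The part cut off by a chord has sum zero. So, between corners of $f$, the heights vary as the uniform $\pm1$ bridge formed by the $(\rho+o(1))d$ signs of $f$. These signs are evenly spread, which identifies the limit. Finally, the $r$-th negative side is at position $2r+O(\max|s_i|)=2r+o(k)$. ∎

### 3.2. A chaining estimate

Let $W_i=\sum_{j<i}(k_{u_j}-1)$ be the Łukasiewicz path. If $u$ is a strict ancestor of $u_i$, let $r_u(i)$ be the number of its children to the right of the ancestral line of $u_i$. Otherwise put $r_u(i)=0$. For $j<i$ we have $r_{u_j}(i)=\min_{[j+1,i]}W-\min_{[j,i]}W$. Hence
$$L_i=\sum_u\ell_u(r_u(i)),\qquad W_i=\sum_ur_u(i),$$
$$\delta(i,j):=\sum_u|r_u(i)-r_u(j)|=W_i+W_j-2\min_{[i,j]}W.$$
If $\delta(i,j)=0$, then $u_i$ and $u_j$ are linked by a chain of last children, so they represent the same vertex of the map. For a set $\mathcal A$ of tree vertices, define $L^{\mathcal A}$ and $\delta^{\mathcal A}$ by restricting the sums to $\mathcal A$.

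Call a random decorated tree *exchangeable* if it is uniform given the multiset of its shapes, or uniform given this multiset and the shape at the root. In both cases, given the tree and the shape at each vertex, the cells are independent and uniform. Moreover, by the cycle lemma, a uniform cyclic shift puts the increments of $W$ in uniformly random order, the first increment being omitted in the second case.

**Lemma 3.2.** *Consider an exchangeable tree, and a set $\mathcal A$ determined by the tree and the shapes. Put $V=\sum_u(k_u-1)^2$. Given the multiset of shapes, for all $y>0$,*
$$\mathbb E\Big[\max_{\delta^{\mathcal A}(i,j)\le y}|L_i^{\mathcal A}-L_j^{\mathcal A}|\Big]\le C\big(y^{1/2}+V^{1/8}y^{1/4}\big).$$

*Proof.* Let $\mathcal N(y)$ be the least number of sets of $\delta$-diameter at most $y$ covering the indices. We first show that
$$\mathbb E[\mathcal N(y)]\le C(1+V/y^2).\tag{3.2}$$
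Let $(\widetilde W_j)_{j\le p}$ be the walk with increments in uniform order. It satisfies $|\widetilde W_p|\le2\sqrt V$. In its Doob decomposition, the martingale has expected quadratic variation at most $V$. The predictable part has increments $(\widetilde W_p-\widetilde W_j)/(p-j)$. Its expected total variation is therefore at most
$$|\widetilde W_p|+\sum_{j<p}\sqrt{\frac V{p(p-j)}}\le4\sqrt V.$$
Cut time whenever $\widetilde W$ has moved by at least $y$ since the previous cut. Between two cuts, one of the two parts moves by at least $y/2$. So the mean number of cuts is at most $4V/y^2+8\sqrt V/y$. Undoing the shift adds a bounded number of intervals, and each interval has $\delta$-diameter at most $4y$. This proves (3.2).

Now condition on the tree and the shapes. The Marcinkiewicz–Zygmund inequality and Lemma 3.1(i) give
$$\|L_i^{\mathcal A}-L_j^{\mathcal A}\|_{16}\le C\,\delta^{\mathcal A}(i,j)^{1/2}.$$
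Chain along nets for $\delta^{\mathcal A}\le\delta$ at the scales $y_h=2^{-h}y$. At each scale, bound the maximum over pairs of net points by the $16$th root of the sum of $16$th powers. The expected maximum in the statement is then at most $C\sum_{h\ge0}\mathcal N(y_h)^{1/8}y_h^{1/2}$. Jensen's inequality and (3.2) conclude. ∎

### 3.3. Convergence in the stable case

**Proposition 3.3.** *Let $\mathbf q$ be critical. Consider a sequence of exchangeable trees, and scales $B\to\infty$ determined by their multisets of shapes. Assume that:*

(a) *$(W_{\lfloor Nt\rfloor}/B)_t$ converges in the Skorokhod sense to a process $X$ whose law is absolutely continuous with respect to that of the $\alpha$-stable excursion;*

(b) *$V/B^2$ is tight;*

(c) *for all $\varepsilon,\eta>0$, with probability tending to $1$, every cell whose size or some face degree exceeds $\eta B$ is $\varepsilon$-good.*

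*Then, jointly with (a), $(L_{\lfloor Nt\rfloor}/\sqrt B)_t$ converges uniformly to the process $Z$ of Example 1. The ranked face degrees, multiplied by $\rho/B$, converge to the ranked jumps of $X$.*

*Proof.* The last claim follows from (a), (c) and $\kappa=\rho$. For the labels we separate large and small cells, as in [LGM11]. Let $\mathcal A=\{u:k_u\le\eta B\}$. By (a), (c) and Lemma 3.1(ii), $(L-L^{\mathcal A})/\sqrt B$ converges uniformly to the continuous process
$$Z^\eta_t=\sum_{s\le t,\ \Delta_s>\eta}\sqrt{\Delta_s}\,\beta_s(x_s^t/\Delta_s).$$

By (a), $\max_i\sum_{u\in\mathcal A}r_u(i)/B$ converges to $\sup G_\eta$, where $G_\eta(t)=X_t-\sum_{s\le t,\,\Delta_s>\eta}x_s^t$. For almost every $t$ we have $X_t=\sum_{s\le t}x_s^t$ (see [CK14, §3.1]), so $G_\eta(t)\to0$ as $\eta\to0$. The inequality $\delta^{\mathcal A}\le\delta$ gives in the limit
$$|G_\eta(t)-G_\eta(t')|\le X_t+X_{t'}-2\inf_{[t,t']}X.$$
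Partitioning $[0,1]$ into finitely many intervals on which $X$ oscillates little, we deduce that $\sup G_\eta\to0$.

Thus $\max\delta^{\mathcal A}/B$ is small in probability in the limit, when $\eta$ is small. By (b) and Lemma 3.2, so is $\max|L^{\mathcal A}|/\sqrt B$. Consequently $Z^\eta$ is uniformly Cauchy in probability as $\eta\to0$. Its limit is $Z$, and the claim follows. ∎

## 4. Scaling limits

### 4.1. From labels to distances

Let $U,U'$ be independent and uniform on $[0,1]$. In each of the three examples of the introduction,
$$D^*(U,U')\overset{(d)}=Z_U-\min Z.\tag{4.1}$$
For the tree, this is the invariance of $\mathcal T_{\mathbf e}$ under re-rooting. In the other two cases it comes from the convergence of bipartite maps, together with their labels, proved in [LGM11, CMR25] and [BM17]. Indeed, the distance between two uniform vertices has the same law as the distance from a uniform vertex to $v_*$. In the Brownian case, (4.1) holds given $\sigma$.

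The following is Le Gall's re-rooting argument [LG13] in our setting.

**Proposition 4.1.** *Consider random maps whose number of vertices tends to infinity, pointed at a uniform vertex and coded by exchangeable trees. Let $B\to\infty$ be a function of the unpointed map. Suppose that $(W/B,L/\sqrt B)$, in time scale $N$, converges to a pair $(X,Z)$ as in one of the three examples. We allow an absolutely continuous change in the law of $X$ and a constant factor in $Z$, and we discard the index $0$ in Examples 2 and 3.*

*Then, along subsequences and jointly, the maps multiplied by $B^{-1/2}$ converge to the quotient of $[0,1]$ by a continuous pseudo-distance $D\le D^*$. Moreover $D(U,U')$ has the law of $Z_U-\min Z$, jointly with any limit of functions of the unpointed maps. If (4.1) holds for $(X,Z)$, then $D=D^*$, so the whole sequence converges to $\mathcal S(X,Z)$.*

*Proof.* As in [LG07], (2.1) makes the functions $B^{-1/2}d(u_{\lfloor Ns\rfloor},u_{\lfloor Nt\rfloor})$ tight, with continuous limits $D\le\mathfrak z$. Take a subsequence, and assume that all convergences are almost sure.

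By exchangeability, the positions of the leaves form a uniform subset, up to a cyclic shift. So their empirical measure tends to Lebesgue measure. The natural correspondence then gives Gromov–Hausdorff–Prokhorov convergence. The identity in law follows from (2.1), because $v_*$ is uniform.

It remains to show that $D(s,t)=0$ when $s<t$ and $s\sim t$. It suffices to find indices with $i/N\to s$, $j/N\to t$ and $\delta(i,j)=0$. Put $h=X_t$. The local minima of $X$ are distinct and are not attained at jumps. After splitting $[s,t]$ at most once, we may therefore assume that $X$ is bounded away from $h$ on compact subsets of $(s,t)$.

If $\Delta_s>0$, let $i$ be the index of the corresponding jump of $W$, and let $j$ be the first return of $W$ to $W_i$. Almost surely, for every jump time $s$, the path $X$ goes below $X_{s-}$ immediately after returning to this level. Hence $j/N\to t$.

If $\Delta_s=0$, fix $r\in(s,t)$ and a small $\varepsilon>0$. Let $i$ be the last index before $rN$ with $W_i\le(h+\varepsilon)B$, and define $j$ as before. By right-continuity at $s$, we have $\liminf i/N>s$, so $\liminf W_i/B>h$. Hence $rN\le j\le(t+o(1))N$. Letting $\varepsilon\to0$ slowly gives $i/N\to s$ and $j/N\to t$.

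Thus $D\le D^*$. Under (4.1), $D(U,U')$ and $D^*(U,U')$ have the same law, so they are equal almost surely. By continuity, $D=D^*$. ∎

### 4.2. Proof of Theorem 1.4

We work with $n+1$ vertices and write $b=b_n$. Let $\mathbb P_n$ be the law of the decorated Galton–Watson tree given that it has $n$ leaves. Point $M_{n+1}$ uniformly and re-root it at a uniform descending edge. Its law is then $\mathbb P_n$ biased by $\mathsf e/\mathsf e'$. This ratio is a function of the shapes, so the tree is exchangeable.

List the cells in lexicographical order and cut the list after each trivial cell. This gives $n$ *blocks*. Without conditioning, blocks are independent and contain on average $R$ cells. Let $\xi_i\ge-1$ be the increment of $W$ over block $i$, and let $\Xi_j=\xi_1+\dots+\xi_j$.

The $\xi_i$ are centered. By Lemma 2.3 and the choice of $b$, $\Xi_n/b$ converges to the stable law with Laplace exponent $\lambda^\alpha$. By the cycle lemma, under $\mathbb P_n$ the blocks are, up to a cyclic shift, independent blocks conditioned on $\Xi_n=-1$.

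Under this conditioning, for $j\le\lceil n/2\rceil$, the first $j$ blocks have density at most
$$C\min(1,e^{-\Xi_j/2b})\tag{4.2}$$
with respect to independent blocks. Indeed, the density at $\Xi_j=z$ is $\mathbb P(\Xi_{n-j}=-1-z)/\mathbb P(\Xi_n=-1)$, which is bounded by the local limit theorem. For $z>0$, split the $n-j$ steps into two halves. One half has sum at most $-z/2$. This has probability $O(e^{-z/2b})$, because $\mathbb E[e^{-\xi_1/b}]=1+O(1/n)$. The other half takes any given value with probability $O(1/b)$.

Apply (4.2) to each half of the blocks. First, $\mathsf e/n$ and $N/n$ converge in $L^1(\mathbb P_n)$ to constants, the second being $R$. Since $\mathsf e'=N-1\ge n$, the bias $\mathsf e/\mathsf e'$ converges to a constant in $L^1$, and may be ignored. Second, hypotheses (b) and (c) of Proposition 3.3 hold with $B=b$, because they hold for $O(n)$ independent cells by Lemma 2.3.

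Hypothesis (a) is Kortchemski's theorem [Kor12]. It states that, for a critical aperiodic offspring law in a stable domain of attraction, the rescaled Łukasiewicz path of the tree with $n$ leaves converges to the normalized stable excursion. Propositions 3.3 and 4.1 now give Theorem 1.4. ∎

This convergence holds jointly with that of the ranked face degrees, which are functions of the unpointed map. Since $D=D^*$, Proposition 4.1 yields a by-product:
$$\text{in Example 1, (4.1) holds conditionally on the ranked jumps of }X.\tag{4.3}$$

### 4.3. Maps with a long boundary

We now prove the first part of Theorem 1.3. We start with *pointed* maps of perimeter $n$, described in Section 2.2. By Lemma 2.2, $K/n\to\kappa$.

Root the boundary cell at a uniform negative side and place it at the root of the tree. This tree is exchangeable. After its first step, $W$ is a random walk run from $K-1$ until it hits $-1$. Let $\mathcal A$ be the set of non-root vertices, and $\underline W_i=\min_{[1,i]}W$. Then
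$$L_i=\ell_{u_0}(\underline W_i)+L^{\mathcal A}_i,$$
and Lemmas 2.2 and 3.1 show that $\ell_{u_0}(\lfloor Kt\rfloor)/\sqrt{\rho n}$ tends to a Brownian bridge.

*Subcritical case.* The sizes of the $K$ subtrees have finite mean. Hence $W_{\lfloor Nt\rfloor}/K\to1-t$, $V=O(n^2)$, and $v/n$ tends to a constant, all in probability. The largest subtree has size $o(n)$, so $\max\delta^{\mathcal A}=o(n)$. Lemma 3.2 gives $\max|L^{\mathcal A}|=o(\sqrt n)$. Proposition 4.1, with $B=\kappa n$, shows that the map multiplied by $(\rho n)^{-1/2}$ tends to $\mathcal T_{\mathbf e}$.

*Regular critical case.* The face degrees in a cell have exponential tails and $m_0<1$, so $\mu$ has exponential moments. By Donsker's theorem, $W/K$ tends to the process $X$ of Example 2, and $v/n^2$ tends to a multiple of $\sigma$. Since $V=O(n^2)$ in probability, Lemma 3.2 shows that $L^{\mathcal A}/\sqrt n$ is tight with continuous limits.

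To identify them, let $\mathsf v(k,r)\le Ck$ be the variance of $\ell(r)$ in a $\mu$-cell of size $k$. We prove the following in the appendix.

**Lemma 4.2.** *If $\mathbf q$ is regular critical, then $\sum_k\mu(k)\sum_{r<k}\mathsf v(k,r)=\operatorname{Var}(\mu)/6$.*

Under the law $\mu(k)\mathbf 1_{0\le r<k}$ on pairs $(k,r)$, the mean of $r$ is $\operatorname{Var}(\mu)/2$. So $\mathsf v(k,r)-r/3$ is centered, and it has exponential moments. By the many-to-one formula, this law governs the successive pairs along ancestral lines. With probability $1-O(n^{-1/2})$, all subtrees have height at most $n^{3/2}$. Chernoff's bound, summed over heights and subtrees, then gives
$$\max_i\Big|\sum_{u\in\mathcal A}\Big(\mathsf v(k_u,r_u(i))-\tfrac13r_u(i)\Big)\Big|=o(n)\quad\text{in probability}.$$

Given the tree, $L^{\mathcal A}$ is a sum of independent centered processes. With high probability they are all bounded by $O(\log n)$. By the last display, the covariance of $L_i^{\mathcal A}$ and $L_j^{\mathcal A}$ is $\frac13\min_{[i,j]}(W-\underline W)+o(n)$. Lindeberg's theorem now shows that $L/\sqrt{\rho n}\to\beta(\underline X)+Z^0/\sqrt3=Z/\sqrt3$. Proposition 4.1 applies with $B=\rho n$.

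*Stable case.* Choose $a_n$ with $b_{a_n}\sim\rho n$; it is regularly varying with index $\alpha$. Then $v/a_n\to\sigma$, where $\sigma$ now denotes the hitting time of $-1$ by the stable process. Take $B=b_v$, so that $K/B\to\Delta_*:=\sigma^{-1/\alpha}$.

Let $p_t$ be the density of the stable process at time $t$. Kendall's identity says that the hitting time of $-x$ has density $t\mapsto xp_t(-x)/t$. So $\Delta_*$ has density $\alpha p_1(-x)$ on $(0,\infty)$.

In order to use (4.3), re-root the map at a uniform descending edge. The probability of the new tree depends only on its shapes, so it is exchangeable. Put its increments in uniform order. Given $K$ and $N$, they form an $(N-1)$-step walk conditioned to end at $-K$, with a step $K-1$ inserted at a uniform position. By the standard invariance principle for bridges, the rescaled path converges to a stable bridge from $0$ to $-\Delta_*$, plus a jump $\Delta_*$ at an independent uniform time.

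Compare this with the stable bridge from $0$ to $0$. By the Mecke formula, its jumps have intensity proportional to $x^{-1-\alpha}p_1(-x)\,dx\,ds$, and removing a marked jump of size $x$ leaves a bridge from $0$ to $-x$. Our limit is therefore this bridge with a marked jump $s$, weighted by $\Delta_s^{1+\alpha}$.

The cyclic shift at the minimum is almost surely continuous, and it turns the bridge into the excursion [Cha97]. So hypothesis (a) of Proposition 3.3 holds, with a density that depends only on the jumps. Hypotheses (b) and (c) follow from Lemmas 2.2 and 2.3, since there are $O(a_n)$ independent cells besides the boundary cell. By (4.3), Proposition 4.1 applies. The map multiplied by $(\rho n)^{-1/2}$ converges to $\Delta_*^{-1/2}\cdot\mathcal S(X,Z)$.

*Removing the point.* The law of $M^{(n)}$ is the pointed law biased by $1/v$. Put $a_n=n$ in the subcritical case and $a_n=n^2$ in the regular case. We claim that $a_n/v$ is uniformly integrable.

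For some $\gamma>0$, the root face has at least $\gamma n$ negative sides, except with exponentially small probability. Since $v\ge K$, this settles the subcritical case. In the critical cases, let $\lambda$ be the number of leaves of one subtree. Its tail is regularly varying with index $-1/\alpha$, where $\alpha=2$ in the regular case, and $\mathbb P(\lambda>a_n)$ is of order $1/n$. Potter's bounds give, for $1\le y\le a_n$,
$$\mathbb P(v\le a_n/y)\le Ce^{-\gamma' n}+\mathbb P(\lambda\le a_n/y)^{\gamma n}\le Ce^{-\gamma'n}+e^{-\gamma'y^{1/3}}.$$
This proves the claim.

The subcritical limit is thus unchanged, and the critical limits are biased by $1/\sigma$. In the regular case we obtain $3^{-1/2}\cdot\mathrm{BD}$. In the stable case $1/\sigma=\Delta_*^\alpha$, so the weight becomes $\Delta_s^{1+2\alpha}$ and we obtain $\mathcal D_\alpha$. ∎

In the stable case we have also shown that the inner face degrees, divided by $n$, converge jointly to the inner face lengths of $\mathcal D_\alpha$. These lengths are the jumps of the stable process before time $\sigma$, under the law biased by $1/\sigma$.

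### 4.4. The boundary

We prove the second part of Theorem 1.3, following [CK15, Ric18]. Let $F_n$ be the partition function of unpointed maps of perimeter $n$, with $F_0=1$. We have $F_n=F_n^\bullet\,\mathbb E[1/v]$, the expectation being under the pointed law. By Section 4.3, $F_nc^{-n}$ is regularly varying with index $-\alpha-1/2$.

Decompose the map at the pinch points of its boundary as in [CK15, §2.3 and Lemma 4.3]. The boundary is the discrete looptree of a tree with $n+1$ vertices, in which each vertex is merged with its last child. A vertex with $j$ children has weight $\widehat F_j$, the partition function for a simple boundary of length $j$, with $\widehat F_0=1$.

Put $t=\sum_nF_nc^{-n-1}<\infty$. Then $\widehat F_jt^{j-1}/c$ is an offspring law whose total progeny equals $n+1$ with probability $F_nc^{-n-1}/t$. Our tree is the corresponding Galton–Watson tree conditioned on its size.

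Let $\varphi$ and $G$ be the generating functions of the offspring and of the progeny, and put $\alpha'=1/(\alpha-1/2)\in(1,2)$. Then $1-G(z)$ is regularly varying in $1-z$ with index $1/\alpha'$. Since $\varphi(G(z))=G(z)/z$, the function $\varphi(s)-s$ is regularly varying in $1-s$ with index $\alpha'$. So the offspring law is critical and in the $\alpha'$-stable domain of attraction.

By [Duq03], the rescaled Łukasiewicz path converges to the stable excursion, and the height is negligible at that scale. These are the hypotheses of the looptree invariance principle [CK14, Theorem 4.1]. Merging last children changes distances by at most a multiple of the height, so the boundary converges to $\mathscr L_{\alpha'}$. ∎

## 5. Study of the percolation cluster

### 5.1. The weights

Let $T_j(a)$ be the total weight of triangulations with a general boundary of length $j$, with weight $r_c$ per vertex and an extra factor $a$ per boundary vertex. By [CK15, Propositions 3.2 and 3.6],
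$$T_j(a)=\tfrac1{12}\,y_a^{j+1}\,\mathbb P(|\tau_a|=j+1),\qquad y_a=\frac{2a-1+\sqrt3}{2\sqrt3}.\tag{5.1}$$
Here $\tau_a$ is a Galton–Watson tree with offspring generating function
$$\varphi_a(s)=\frac{2a-1+\sqrt3\,s+(1-s)^{3/2}}{2a-1+\sqrt3}.$$

A face of degree $d$ of a cluster is either an empty triangle, or is filled by a necklace of triangles around a triangulation with black boundary. By [BCM19, §2.2], its fillings have total weight
$$I_d=\mathbf 1_{d=3}+\sum_{j\ge0}\binom{d+j-1}{j}T_j(1-a).$$
Put $x=ar_c$ and $q_d=x^{d/2-1}I_d$. By Euler's formula, the cluster in the Boltzmann triangulation has law proportional to $w$, and $F_d=x^{-1-d/2}T_d(a)$.

By [CK15, Proposition 4.2], the finite hull of perimeter $n$ in the UIPT is distributed according to the weights defining $T_n(a)$. Hence $\mathcal C_a(n)$ has the law of $M^{(n)}$.

We use two further known facts.

- The sequence $\mathbf q$ is admissible, subcritical for $a<1/2$, and critical for $a\ge1/2$ [BCM19, Theorem 1.1].
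- The series $\sum F_dz^{-d-1}$ extends analytically off the segment $[S-2\sqrt R,\,S+2\sqrt R]=[(1-2\rho)c,\,c]$, and is singular at both ends. This is the one-cut property; see [Mén22, §3.2].

### 5.2. Proofs of Theorems 1.1 and 1.2(ii)

Let $a>1/2$. The tree $\tau_{1-a}$ is supercritical, so $T_j(1-a)=O(y^j)$ for some $y<y_{1-a}=1-y_a$. Hence $I_d=O((1-y)^{-d})$. Since $c\le y_a/\sqrt x$, we get $\pi_d\le q_dc^d=O((y_a/(1-y))^d)$. So $\mathbf q$ is regular critical.

Let $a=1/2$, so that $y_a=1/2$ and $x=1/(24\sqrt3)$. The generating function $G$ of $|\tau_a|$ is the inverse of $s\mapsto s/\varphi_a(s)$. Its singularities are $1$ and $-2$; the latter is the image of the critical point $s=-2$. Therefore $c=1/(2\sqrt x)$ and $1-2\rho=-1/2$, that is, $\rho=3/4$.

Singularity analysis gives $\mathbb P(|\tau_a|=j)\sim Aj^{-5/3}$, with $A=3^{1/3}/|\Gamma(-2/3)|$. The numbers $\binom{d+j-1}{j}2^{-d-j}$ form a negative binomial law, which is exponentially concentrated around $d$. So (5.1) gives $2^{-d}I_d\sim(A/24)\,d^{-5/3}$, and
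$$\pi_d=x^{-1}2^{-d}I_d\,\mathbb P(Y_d=0)\sim A\sqrt{2/\pi}\;d^{-13/6}.$$
Thus $\mathbf q$ is $7/6$-stable, and we may take $b_n=(\mathfrak s n)^{6/7}$. Theorems 1.1 and 1.2(ii) now follow from Theorems 1.3 and 1.4. ∎

### 5.3. The infinite face

From now on $a=1/2$. The cluster in the UIPT is finite, and exactly one of its faces has an infinite filling.

By [CK15, Proposition 3.4 and Corollary A.7], the part of $T_j(1/2)$ coming from triangulations with $p$ vertices is equivalent to $T_j^\infty p^{-5/2}$ as $p\to\infty$, where $2^jT_j^\infty\sim Cj^{1/3}$. Define
$$I_d^\infty=\sum_j\binom{d+j-1}{j}T_j^\infty,\qquad \psi(d)=I_d^\infty/I_d.$$
The same concentration argument gives $\psi(d)\sim C'd^2$, with $C'>0$.

Summing over necklaces as in [CK15, Proposition 4.2], the infinite face contributes $I_d^\infty$ instead of $I_d$. In particular, when the root edge has two white ends, the cluster has law proportional to
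$$w(M)\Psi(M),\qquad\Psi(M)=\sum_f\psi(\deg f).$$
This is the formula of [Mén22, §4].

*Proof of Theorem 1.2(i).* When the root edge goes from white to black, the outer necklace is counted by $\binom{n+j}{n}$. Given perimeter $n$, the probabilities of a finite and of an infinite hull are therefore proportional to $T_nI^\infty_{n+1}$ and $T_n^\infty I_{n+1}$. These two quantities are equivalent. So the cluster has density
$$\Big(\tfrac12+o(1)\Big)\Big(1+\sum_{f\text{ inner}}\frac{\psi(\deg f)}{\psi(n+1)}\Big)$$
with respect to the law of $\mathcal C_{1/2}(n)$.

Realize the convergence of Section 4.3 almost surely. The lower limit of this density is at least $(1+\Sigma)/2$, where $\Sigma$ is the sum of the squared inner face lengths of $\mathcal D_\alpha$. By Scheffé's argument, it suffices to show that $\mathbb E[\Sigma]=1$.

The computation is of the type made in [CCM20]. The Lévy measure is $y^{-1-\alpha}dy/\Gamma(-\alpha)$, and $\mathbb E[1/\sigma]=\Gamma(1+\alpha)$. The cycle lemma, the Mecke formula and Kendall's identity give
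$$\mathbb E[\Sigma]=\frac1{\Gamma(1+\alpha)\Gamma(-\alpha)}\int_0^\infty y^{1-\alpha}\int_0^\infty\frac{p_t(-1-y)}t\,dt\,dy=\frac1{\Gamma(1+\alpha)\Gamma(-\alpha)}\int_0^\infty\frac{y^{1-\alpha}}{1+y}\,dy=1.\qquad\blacksquare$$

*Proof of Theorem 1.2(iii).* Use the notation of Section 4.2. The cluster with $n+1$ vertices is coded by $\mathbb P_n$ biased by $(\mathsf e/\mathsf e')\Psi$.

By (4.2) and Lemma 2.1, the faces of degree at most $\eta b$ contribute to $\mathbb E_n[\Psi]$ at most
$$Cn\sum_{d\le\eta b}\nu_dd^2\le C\eta^{2-\alpha}b^2.$$
By Proposition 3.3, $\Psi/b^2$ therefore converges to a multiple of $\sum_s\Delta_s^2$, jointly with the map. It remains to prove that $(\mathsf e/\mathsf e')\Psi/b^2$ is uniformly integrable.

Let $y>1$ be the ratio of $S$ to the value of the second sum in (2.2) when $R$ is replaced by $R/2$. Give an extra weight $1/2$ to each negative side and $y$ to each chord. By induction on the height of the tree of faces, planted cells with their chord still have total weight at most $S$. So the size $k$ and the number of chords $h$ of a $\mu$-cell satisfy $\mathbb E[2^{-k}y^h]\le1$. Hence $(h-Ck)^+$ has an exponential tail for large $C$.

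It follows that the face degrees in block $i$ sum to at most $C(|\xi_i|+\omega_i)$, where $\omega_i$ is a function of the block with finite moments of all orders. Under $\mathbb P_n$ we have $\sum|\xi_i|\le2n$. Thus (4.2) shows that $\mathsf e/\mathsf e'\le\mathsf e/n$ is bounded in $L^6$.

Next, $\Psi\le C\sum_i(\xi_i^2+\omega_i^2)$, and $n=o(b^2)$. For $p\in\{2,4\}$, regular variation gives $\mathbb E[\xi_1^pe^{-\xi_1/2b}]=O(b^p/n)$. Expanding the square and using the exponential factor in (4.2), we get $\mathbb E_n[(\sum\xi_i^2)^2]=O(b^4)$. So $\Psi/b^2$ is bounded in $L^2$, and the product is bounded in $L^{3/2}$. This proves the convergence.

Finally, the probability of having $n+1$ vertices is proportional to
$$\frac1{n+1}\cdot\frac{\mathbb P(\Xi_n=-1)}n\cdot\mathbb E_n\Big[\frac{\mathsf e}{\mathsf e'}\Psi\Big].$$
The variable $\xi_1$ has span $1$, since all $q_d$ are positive. By the local limit theorem, this expression is equivalent to a constant times $n^{-2}b_n$, hence to a constant times $n^{-8/7}$. ∎

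## 6. Comments

**Other clusters.** Theorems 1.3 and 1.4 use only the nature of the weight sequence. They apply to any cluster or gasket once its weights are known to be $\alpha$-stable. Such weights are studied for bond percolation in [BCM19], for Ising clusters in [AM22], and for $O(N)$ models with loops on triangles in [BBG12].

In particular, Theorem 1.3 gives the relation $1+1/\alpha'=\alpha+1/2$ conjectured in [CK15, §5.3], with no parity assumption, for every loop model whose gasket weights are $\alpha$-stable with $\alpha<3/2$. We do not establish the phase diagram of these models here.

**What remains open.** The critical cluster and its boundary live on different scales, $n^{1/2}$ and $n^{2/3}$, and we prove their convergences separately. We expect joint convergence, with the looptree a measurable function of $\mathcal D_{7/6}$. We have not proved this.

## Appendix: proofs of the technical lemmas

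### A.1. Proof of Lemma 2.3

By Lemma 2.1 and the local limit theorem, $R\nu_d=(\rho+o(1))\pi_d$. Let $H$ be the largest face degree in a $\mu$-cell. By Lemma 2.2, a distinguished large face is with high probability the unique largest one. Summing over its degree gives
$$R\,\mathbb P(H>x)\sim\rho\,\bar\pi(x),\qquad\mathbb P(H>x,\text{ not }\varepsilon\text{-good})=o(\bar\pi(x)).$$
On a good cell, $|k-\rho H|\le\varepsilon H$. Both claims therefore follow once we show that, for some $\gamma>0$,
$$\mathbb P(k>x,\ H\le\gamma x)=o(\bar\pi(x)).\tag{A.1}$$

Explore the tree of faces. The non-root faces provide independent pairs $(d_i,c_i)$, giving their degree and their number of children. We have $c_i\le d_i$, $\mathbb E[c_i]=m_0<1$ and $\mathbb P(d_i>x)=O(\bar\pi(x))$. Fix $g>0$ with $g\,\mathbb E[d_i]<1/4$, and put $j=\lfloor gx\rfloor$.

On the event in (A.1), either there are more than $j$ non-root faces, or there are at most $j$. These two cases imply respectively
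$$\sum_{i\le j}c_i\mathbf 1_{d_i\le\gamma x}\ge j-\gamma x\qquad\text{and}\qquad\sum_{i\le j}d_i\mathbf 1_{d_i\le\gamma x}\ge x-\gamma x.$$
For small $\gamma$, each inequality requires a deviation from the mean of at least $g'x$, where $g'>0$ does not depend on $\gamma$. The summands are at most $\gamma x$, and their total variance is at most $x^{3-\alpha+o(1)}$. Bennett's inequality bounds both probabilities by $x^{-(\alpha-1)g'/\gamma+o(1)}$. Taking $\gamma$ small proves (A.1). ∎

### A.2. Proof of Lemma 4.2

The computation is related to the linearized two-point equations of [BG12]. Let $Q(x)=\sum_dq_dx^{d-1}$, whose radius of convergence exceeds $c$. Write $x_\theta=S+2\sqrt R\cos\theta$, and let $\langle\cdot\rangle$ denote the average over $\theta\in[0,2\pi]$. Then
$$m_h=\langle Q'(x_\theta)\cos h\theta\rangle,\qquad\langle Q(x_\theta)\cos\theta\rangle=(R-1)/\sqrt R.$$
Put $J=\langle Q''(x_\theta)(1+\cos\theta)^2\rangle$.

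*The variance of $\mu$.* Replace the weight $R$ of a negative side by a variable $x\le R$, so that $S$, $m_0$ and $m_1$ become functions of $x$. As in Lemma 2.1, the series $\Phi(x)=\sum A_kx^k$ satisfies
$$\Phi'=m_0+\frac{m_1^2}{1-m_0},\qquad S'=\frac{m_1}{\sqrt x\,(1-m_0)}.$$
At $x=R$ we have $m_1=1-m_0$. Hence the derivative of $x_\theta$ is $(1+\cos\theta)/\sqrt R$, and $\Phi''=2(m_0+m_1)'$. Therefore
$$\operatorname{Var}(\mu)=R\,\Phi''(R)=2\sqrt R\,J.$$

*The labels.* Set $\Lambda(u)=\sum_k\mu(k)\sum_{r<k}\mathbb E[e^{2iu\ell(r)}\mid k]$, and
$$g_h(u)=\Big\langle\frac{Q(x_{\theta+u})-Q(x_{\theta-u})}{x_{\theta+u}-x_{\theta-u}}\cos h\theta\Big\rangle.$$
Expand the quotient as $\sum_dq_d\sum_{j+j'=d-2}x_{\theta+u}^jx_{\theta-u}^{j'}$. We see that $g_h$ counts a face with two marked sides, $h$ of which are negative, the others being chords. Each configuration receives the factor $e^{2iuy}$, where $y$ is the height difference between the midpoints of the marked sides.

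Two negative sides of a cell are equal, or lie in the same face, or are linked by a unique chain of faces. Thus
$$\Lambda=1-\frac1R+g_2+\frac{g_1^2}{1-g_0}.$$
Since $x_{\theta+u}-x_{\theta-u}=-4\sqrt R\sin\theta\sin u$, we have $g_0-g_2=\langle Q(x_\theta)\cos\theta\rangle/\sqrt R=1-1/R$. Hence $\Lambda=g_0+g_1^2/(1-g_0)$. The $g_h$ are even and $g_1(0)=1-g_0(0)$, so $\Lambda''(0)=2(g_0+g_1)''(0)$.

The quotient in the definition of $g_h$ equals
$$Q'(x_\theta)+u^2\Big(-\sqrt R\cos\theta\,Q''(x_\theta)+\tfrac23R\sin^2\theta\,Q'''(x_\theta)\Big)+O(u^4).$$
Integration by parts gives
$$2\sqrt R\,\langle(1+\cos\theta)\sin^2\theta\,Q'''(x_\theta)\rangle=\langle(1+\cos\theta)(2\cos\theta-1)\,Q''(x_\theta)\rangle.$$
So the coefficient of $u^2$ in $g_0+g_1$ is $-\sqrt R\,J/3$. The sum in the lemma is $-\Lambda''(0)/4=\sqrt R\,J/3$, which equals $\operatorname{Var}(\mu)/6$. ∎

## References

- [AA21] L. Addario-Berry, M. Albenque, Convergence of non-bipartite maps via symmetrization of labeled multitype trees, *Ann. H. Lebesgue* 4 (2021).
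- [AM22] M. Albenque, L. Ménard, Geometric properties of spin clusters in random triangulations coupled with an Ising model, arXiv:2201.11922.
- [Ang03] O. Angel, Growth and percolation on the uniform infinite planar triangulation, *Geom. Funct. Anal.* 13 (2003).
- [AS03] O. Angel, O. Schramm, Uniform infinite planar triangulations, *Comm. Math. Phys.* 241 (2003).
- [BBG12] G. Borot, J. Bouttier, E. Guitter, More on the O(n) model on random maps via nested loops: loops with bending energy, *J. Phys. A* 45 (2012).
- [BCM19] O. Bernardi, N. Curien, G. Miermont, A Boltzmann approach to percolation on random triangulations, *Canad. J. Math.* 71 (2019).
- [BDG04] J. Bouttier, P. Di Francesco, E. Guitter, Planar maps as labeled mobiles, *Electron. J. Combin.* 11 (2004).
- [BG12] J. Bouttier, E. Guitter, Planar maps and continued fractions, *Comm. Math. Phys.* 309 (2012).
- [BM17] J. Bettinelli, G. Miermont, Compact Brownian surfaces I. Brownian disks, *Probab. Theory Related Fields* 167 (2017).
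- [CCM20] L. Chen, N. Curien, P. Maillard, The perimeter cascade in critical Boltzmann quadrangulations decorated by an O(n) loop model, arXiv:1702.06916.
- [Cha97] L. Chaumont, Excursion normalisée, méandre et pont pour les processus de Lévy stables, *Bull. Sci. Math.* 121 (1997).
- [CK14] N. Curien, I. Kortchemski, Random stable looptrees, *Electron. J. Probab.* 19 (2014).
- [CK15] N. Curien, I. Kortchemski, Percolation on random triangulations and stable looptrees, *Probab. Theory Related Fields* 163 (2015). Numbering follows arXiv:1307.6818.
- [CMR25] N. Curien, G. Miermont, A. Riera, The scaling limit of planar maps with large faces, arXiv:2501.18566.
- [Duq03] T. Duquesne, A limit theorem for the contour process of conditioned Galton–Watson trees, *Ann. Probab.* 31 (2003).
- [JS15] S. Janson, S. Ö. Stefánsson, Scaling limits of random planar maps with a unique large face, *Ann. Probab.* 43 (2015).
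- [Kor12] I. Kortchemski, Invariance principles for Galton–Watson trees conditioned on the number of leaves, *Stochastic Process. Appl.* 122 (2012).
- [LG07] J.-F. Le Gall, The topological structure of scaling limits of large planar maps, *Invent. Math.* 169 (2007).
- [LG13] J.-F. Le Gall, Uniqueness and universality of the Brownian map, *Ann. Probab.* 41 (2013).
- [LGM11] J.-F. Le Gall, G. Miermont, Scaling limits of random planar maps with large faces, *Ann. Probab.* 39 (2011).
- [Mar18] C. Marzouk, On scaling limits of planar maps with stable face-degrees, arXiv:1803.07899.
- [Mar22] C. Marzouk, Scaling limits of random looptrees and bipartite plane maps with prescribed large faces, arXiv:2202.08666.
- [Mén22] L. Ménard, Percolation probability and critical exponents for site percolation on the UIPT, arXiv:2201.11920.
- [Mie06] G. Miermont, An invariance principle for random planar maps, *DMTCS Proc.* AG (2006).
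- [Ric18] L. Richier, Limits of the boundary of random planar maps, *Probab. Theory Related Fields* 172 (2018).
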